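\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{ques}{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\hd}{hd}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\mc}{\mathcal}

\begin{document}

\title{Homological dimension of discrete subgroups of $\SL(3,\R)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
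\noindent We prove that a discrete, torsion-free, Zariski-dense subgroup of $\SL(3,\R)$ is a lattice if and only if its homological dimension is at least three. Nothing is assumed about the injectivity radius, the limit cone, or finite generation. For $\SL(3,\R)$, this proves a conjecture of Connell--McReynolds--Wang and answers their question about the borderline dimension. In particular, torsion-free thin subgroups of $\SL(3,\Z)$ have homological dimension at most two. The main new input is a bound for the growth indicator on the walls of the Weyl chamber, which we deduce from an estimate for Furstenberg sets.
\end{abstract}

\section{Introduction}

\subsection{Motivation}

Let $G$ be a non-compact simple Lie group whose symmetric space has dimension $n$ and rank $r$, and let $\Ga<G$ be discrete and torsion-free. The \textbf{homological dimension} $\hd(\Ga)$ is the largest $k$ such that $H_k(\Ga;V)\neq0$ for some $\Z\Ga$--module $V$. Lattices satisfy $n-r\le\hd(\Ga)\le n$ by Borel--Serre \cite{BS}. Connell--McReynolds--Wang conjectured that a finitely generated Zariski-dense $\Ga$ with $\hd(\Ga)>n-r$ is a lattice \cite[Conjecture 1]{CMW}. They also asked whether $\hd(\Ga)\ge n-r$ suffices when $G$ has Property (T), in which case homological dimension would detect lattices exactly \cite[Question 1]{CMW}. In type $\mathrm A_r$ they proved $\hd(\Ga)<n-r/8$ for non-lattices, assuming a lower bound on the injectivity radius and a condition on the growth indicator. For $\SL(3,\R)$ this reads $\hd(\Ga)\le4$, while their question predicts $\hd(\Ga)\le2$.

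The dimension $n-r$ is of a different nature from those above it. Higher rank vanishing theorems, such as those of \cite{FL,BBBS}, concern codimension less than $r$. In codimension $r$ there are essential cycles. For instance, $\SL(3,\R)$ contains as discrete subgroups the integral Heisenberg group, lattices in $\mathrm{Sol}$, and products of surface groups with $\Z$. All three have homological dimension $3$, as does $\SL(3,\Z)$ virtually. A spectral gap cannot exclude such cycles, so Zariski density must enter in an essential way.

The group $\SL(3,\R)$ is a well-known test case. Kapovich asked which groups embed in $\SL(3,\Z)$ \cite{Ka}. Its thin (that is, Zariski-dense and infinite index) subgroups include free groups and surface groups \cite{LRT}. Labourie asked whether a finite volume hyperbolic $3$--manifold group can be discrete and Zariski-dense in $\SL(3,\R)$; see \cite[Remark 1]{CMW}. Canary--Tsouvalas \cite{CT} showed that Anosov subgroups of $\SL(3,\R)$ are virtually free groups or surface groups. For results beyond the Anosov case, see \cite{DT,DH}.

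\subsection{Main results}

From now on $G=\SL(3,\R)$.

\subsubsection{Growth bounds}

Let $\psi_\Ga$ be Quint's growth indicator \cite{Qu} and $\rho$ the half sum of the positive roots. The general estimate behind \cite{CMW} is that of Lee--Oh \cite{LO}, which here says that $\psi_\Ga\le\frac32\rho$ for non-lattices. On the walls we lower this to the tempered bound.

\begin{thm}\label{thm:wall}
Let $\Ga<\SL(3,\R)$ be a discrete, Zariski-dense subgroup which is not a lattice. Then $\psi_\Ga\le\rho$ on both walls of the Weyl chamber.
\end{thm}

\subsubsection{Homological dimension bounds}

Our main theorem settles Conjecture 1 and Question 1 of \cite{CMW} for $\SL(3,\R)$.

\begin{thm}\label{thm:main}
Let $\Ga<\SL(3,\R)$ be a discrete, torsion-free, Zariski-dense subgroup. If $\Ga$ is not a lattice, then $\hd(\Ga)\le2$. Thus $\Ga$ is a lattice if and only if $\hd(\Ga)\ge3$.
\end{thm}

Surface groups attain the bound, and the examples above show that Zariski density is needed. Since $\hd$ does not increase on passing to subgroups, we obtain the following.

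\begin{cor}
Every torsion-free thin subgroup of $\SL(3,\Z)$, or of any other lattice in $\SL(3,\R)$, has homological dimension at most $2$. A discrete, torsion-free, Zariski-dense subgroup of $\SL(3,\R)$ which contains the fundamental group of a closed aspherical $3$--manifold is a lattice.
\end{cor}

We outline the proofs. Seen from a typical point of the symmetric space, the orbit points in the two singular directions form a configuration of points and lines in the projective plane. If Theorem \ref{thm:wall} failed, this would be a Furstenberg configuration, and a theorem of Orponen--Shmerkin \cite{OS} would produce still faster growth (\S\ref{sec:wall}). It follows that the singular conical limit set has finite length and misses almost every line (\S\ref{sec:limit}).

A $3$--cycle for $\Ga$ has an intersection number with almost every flat, which gives a cocycle $f$ on triangles in the projective plane. We show that $f$ is carried by the singular directions (\S\ref{sec:cocycle}). We then prove that $f=0$, by one argument when $\Ga$ grows slowly (\S\ref{sec:slow}) and by another when it grows quickly (\S\ref{sec:fast}). Finally, if $f=0$ then the cycle can be pushed into the thin part, where it bounds (Appendix \ref{app}).

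\subsection{Some final questions}

We treat only $\SL(3,\R)$, and the incidence geometry of the real projective plane is used throughout.

\begin{ques}
Does the method extend to the other groups of real rank two, with the projective plane replaced by a generalized polygon?
\end{ques}

For groups of type $\mathrm{FP}_\infty$, Theorem \ref{thm:main} bounds the cohomological dimension as well.

\begin{ques}
Does every finitely generated, torsion-free, thin subgroup of $\SL(3,\Z)$ have cohomological dimension at most $2$?
\end{ques}

\section{The symmetric space of $\SL(3,\R)$}

\subsection{Setup}

Throughout, $\Ga<G$ is discrete, Zariski-dense and of infinite covolume. From \S\ref{sec:cocycle} on it is also torsion-free. Put $K=\SO(3)$, $X=G/K$, $o=eK$ and $M=\Ga\backslash X$. Let $\PP$ be the projective plane and $\PP^*$ its space of lines. For $g=k\diag(\sigma_1,\sigma_2,\sigma_3)k'$ with $\sigma_1\ge\sigma_2\ge\sigma_3>0$, set
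\[
a(g)=\log\frac{\sigma_1}{\sigma_2},\quad b(g)=\log\frac{\sigma_2}{\sigma_3},\quad \theta=a+b,\quad p(g)=k[e_1],\quad \ell(g)=k[e_1,e_2].
\]
Thus $\theta$ is the value of $\rho$ on the Cartan projection, and $a(g^{-1})=b(g)$. The set of $g$ with $(a,b)$ in a unit square has volume $\asymp e^{2\theta}$. The automorphism $g\mapsto (g^{T})^{-1}$ exchanges points with lines, so each of our statements has a \textbf{dual}. The letter $C$ denotes varying constants.

We use two elementary estimates. For $g,h\in G$,
\begin{equation}\label{eq:p}
d(p(gh),p(g))\le C\frac{\|g\|\,\|h\|}{\|gh\|}\,e^{-a(g)}.
\end{equation}
For a compact set $\Omega\subset G$,
\begin{equation}\label{eq:hit}
\vol\{g\in\Omega: gh\in\ga\Omega\}\le Ce^{-2\theta(h)},
\end{equation}
and this set is empty unless the Cartan projections of $h$ and $\ga$ are within $C$ of each other. Since $L^2(\Ga\backslash G)$ has no invariant vectors, averaging over $KgK$ has norm at most $C(1+\theta(g))e^{-\theta(g)/2}$ on it \cite{Oh}. Consequently
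\begin{equation}\label{eq:T}
\#\{\ga\in\Ga:\theta(\ga)\le T\}\le e^{(3/2+o(1))T}.
\end{equation}

The visual boundary $\partial X$ contains $\PP$ and $\PP^*$. It is the union of its chambers, one arc from $p$ to $\ell$ for each flag $p\in\ell$. A \textbf{sector} is the cone from a point of $X$ over a chamber. We call a subset of $X$ \textbf{transient} if each of its bounded neighborhoods contains only finitely many points of $\Ga o$. A subset of $\partial X$ is transient if the cone over it is; this does not depend on the apex. By \eqref{eq:T} we have $\sum_\ga e^{-2\theta(\ga)}<\infty$. So \eqref{eq:hit} and the Borel--Cantelli lemma show that \emph{almost every chamber, and hence almost every flat, is transient}.

\subsection{Leaves}

Let $H\cong\GL(2,\R)$ be the stabilizer of the point $[e_3]$ and the line $[e_1,e_2]$. We call $g\in G$ a \textbf{frame}, with base point $go$ and \textbf{leaf} $gHo$. The leaf is the parallel set determined by $p=g[e_3]$ and $\ell=g[e_1,e_2]$. It is the product of a hyperbolic plane, whose boundary we identify with $\ell$, and a vertical line running from $p$ up to $\ell$. We normalize so that $\diag(\sigma_1,\sigma_2,\sigma_3)$ moves $o$ a horizontal distance $a$ and raises its height by $a+2b$.

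For $x$ in the leaf, the \textbf{upper cone} $U_x$ consists of the points whose height above $x$ is at least their horizontal distance from $x$. It is the union of the sectors from $x$ over the flags $(y,\ell)$ with $y\in\ell$. Its boundary $\partial U_x$ is the cone over the circle $\ell\subset\PP$. The \textbf{lower cone} $D_x$ is defined dually, using the flags $(p,py)$. Restricting $y$ to an interval $I\subset\ell$ defines $U_x(I)$ and $D_x(I)$.

\begin{lemma}\label{lem:rec}
Let $\mc A\subset\Ga\backslash G$ be a measurable set of frames whose leaves are not transient. For almost every $g\in\mc A$, the set of $h\in H$ with $gh\in\mc A$ which do not lower heights has infinite measure. The same holds for those which do not raise heights.
\end{lemma}

\begin{proof}
Otherwise one of these two measures is bounded on a set $\mc A'\subset\mc A$ of finite positive measure. Let $n(g)$ be the measure of $\{h:gh\in\mc A'\}$. It is constant along $H$--orbits, and the measure-preserving involution $(g,h)\mapsto(gh,h^{-1})$ shows that it is integrable on $\mc A'$. For compact $Q\subset\Ga\backslash G$, the same involution gives
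\[
\int_{\mc A'}\frac{|\{h:gh\in Q\}|}{1+n(g)}\,dg\le\vol(Q).
\]
So almost every frame in $\mc A'$ has a transient leaf, a contradiction.
\end{proof}

\subsection{Schottky semigroups}

The material here is standard; compare \cite{AMS,Be,Qu,Sk}. After conjugation, $\Ga$ contains a diagonal matrix $\ga_0$ whose entries strictly decrease in absolute value. Fix a small closed disc $O\subset\PP$ around $[e_1]$, and a smaller one $O^*\subset\PP^*$ around $[e_1,e_2]$ all of whose lines meet $O$. Let $\mc O$ be the set of flags in $O\times O^*$.

Fix $\eps>0$ much smaller than these discs. Let $\mc S$ be the semigroup generated by the matrices $n^-dn^+$, where $n^-$ and $n^+$ are lower and upper unipotent with $\|n^\pm-1\|\le\eps$, and $d$ is diagonal with $|d_2/d_1|,|d_3/d_2|\le\eps$. It is closed under transposition. In a product, rewrite each middle factor $n^+n^-$ in lower--diagonal--upper form and move its unipotent parts across the diagonal factors, which contract them. This shows that every $w\in\mc S$ has the form $n^-dn^+$ with $\|n^\pm-1\|\le2\eps$, and that $d$ is multiplicative up to bounded factors. We obtain the following properties, with uniform constants.
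\begin{itemize}
\item[(S1)] $|a(ww')-a(w)-a(w')|\le C$, and likewise for $b$.
\item[(S2)] $w$ maps $O$ and $O^*$ into themselves, and $p(w)\in wO$. Up to projective maps of bounded distortion, $w|_O$ is $(x,y)\mapsto(e^{-a(w)}x,e^{-\theta(w)}y)$. So $wO$ is comparable to an $e^{-a(w)}\times e^{-\theta(w)}$ rectangle along any line of $wO^*$. Dually, $wO^*$ has area $\asymp e^{-a(w)-2b(w)}$.
\item[(S3)] For every flag in $w\mc O$, the point $wo$ is within distance $C$ of the point with coordinates $(a(w),b(w))$ in the sector from $o$ over that flag.
\end{itemize}
For (S3), the same rewriting gives $w=nd\cdot(\text{bounded})$, where $n$ is bounded and represents the flag. The upper triangular Iwasawa factor of $n$ stays bounded when moved across $d$.

\begin{lemma}\label{lem:AMS}
There is a finite set $F\subset\Ga$ such that $FgF$ meets $\mc S$ for every $g\in G$.
\end{lemma}

\begin{proof}
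By Zariski density and compactness, there are a finite set $F_0\subset\Ga$ and $c>0$ such that each $F_0gF_0$ contains an element $g'$ with $|g'_{11}|\ge c\|g'\|$ and $|(g'^{-1})_{33}|\ge c\|g'^{-1}\|$. Then $g'=n^-dn^+$ with $n^\pm$, $d_2/d_1$ and $d_3/d_2$ bounded. So $\ga_0^kg'\ga_0^k\in\mc S$ for a fixed large $k$.
\end{proof}

\section{Proof of Theorem \ref{thm:wall}}\label{sec:wall}

Inversion exchanges the two walls, so we must show that
\[
\kappa:=\inf_{\beta>0}\ \limsup_{T\to\infty}\frac1T\log\#\{\ga\in\Ga:a(\ga)\le T,\ b(\ga)\le\beta T\}
\]
is at most $1$. Suppose that $\kappa=1+c$ with $c>0$. By \eqref{eq:T}, $c\le1/2$.

We work along a sequence of scales $\delta=e^{-T}\to0$. Write $A\lessapprox B$ for $A\le\delta^{-o(1)}B$, and $A\approx B$ if also $B\lessapprox A$. A probability measure is \textbf{$s$--Frostman} if balls of radius $r\ge\delta$ have mass $\lessapprox r^s$. The following is \cite[Thm 1.3]{OS} with $(s,t)=(c,2c)$, combined with the discrete Frostman lemma recalled in \cite[\S2]{OS}.

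\begin{thm}[Orponen--Shmerkin]\label{thm:OS}
For $0<c<1$ there is $\eps(c)>0$ with the following property. Let $\mc L$ be a finite set of lines, and let $\mc P\subset\PP$ carry a $2c$--Frostman measure. Suppose that for each point of $\mc P$, the lines of $\mc L$ at distance $\lessapprox\delta$ from it carry a $c$--Frostman measure. Then $|\mc L|\ge\delta^{-2c-\eps(c)}$ for small $\delta$.
\end{thm}

\medskip\noindent\textbf{Step 1: relative positions.} Say that $g$ has \textbf{type I} if $a(g)=T+o(T)$ and $b(g)=o(T)$, and \textbf{type II} if $g^{-1}$ has type I. Let $A_y$ be the matrix which is $\delta^{-1}$ on $y\in\PP$ and $1$ on $y^\perp$. Up to scalars and right factors of norm $\lessapprox1$, an element of type I is $A_{p(g)}$, and one of type II is $A_{\ell(g)^\perp}^{-1}$. The products $A_y^{\pm1}A_{y'}^{\pm1}$ can be computed in the plane spanned by $y$ and $y'$. We find
\begin{equation}\label{eq:same}
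\delta\|g^{-1}g'\|\approx\delta+d(p(g),p(g'))\quad\text{or}\quad\delta\|g^{-1}g'\|\approx\delta+d(\ell(g),\ell(g'))
\end{equation}
when both elements have type I, or both have type II, respectively. When $g$ has type II and $g'$ has type I,
\begin{equation}\label{eq:mixed}
e^{a(g^{-1}g')}\approx(\tau/\delta)^2,\qquad e^{b(g^{-1}g')}\approx1/\tau,\qquad\text{where }\tau=\delta+d(p(g'),\ell(g)).
\end{equation}
In particular, $g^{-1}g'$ has type II exactly when $\tau\approx\delta$.

\medskip\noindent\textbf{Step 2: a well distributed set.} For a sequence $T_0\to\infty$ there are $e^{(1+c+o(1))T_0}$ elements $s\in\Ga$ with $a(s)=T_0+O(1)$ and $b(s)=o(T_0)$. By Lemma \ref{lem:AMS} we may take them in $\mc S$. By \eqref{eq:same} and discreteness, a ball of radius $Ce^{-T_0}$ contains $p(s)$ for at most $e^{o(T_0)}$ of them, and similarly for $p(s^T)$. So we can pass to a subset $S_0$ of the same exponential size for which the sets $sO$ are $e^{-T_0}$--separated, and so are the sets $s^TO$.

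Let $S=S_0^n$ with $n\to\infty$, and put $T=nT_0$. By (S1) and (S2), two words with different prefixes of length $k$ have points $p(w)$ at distance at least $e^{-kT_0-o(T)}$. The same applies to suffixes and the lines $\ell(w^{-1})=p(w^T)^\perp$. Thus $S$ consists of $\approx\delta^{-1-c}$ elements of type I, and for $w$ uniform in $S$ the laws of $p(w)$ and $\ell(w^{-1})$ are both $(1+c)$--Frostman.

\medskip\noindent\textbf{Step 3: incidence graphs.} For $w\in S$ put
\[
N_w=\{g\in G: a(g)\le1,\ |b(g)-T|\le1,\ d(p(w),\ell(g))\le\delta\},
\]
so that $\vol(N_w)\asymp\delta^{-1}$. For $g\in G$, let $\mc G_g$ be the finite bipartite graph with an edge from the left vertex $\ga$ to the right vertex $\ga w$ whenever $\ga^{-1}g\in N_w$. For a left vertex $\ga$, the element $g^{-1}\ga$ has type I, and we label $\ga$ by the point $p(g^{-1}\ga)$. For a right vertex $\ga'$, the element $g^{-1}\ga'$ has type II by \eqref{eq:mixed}, and we label $\ga'$ by the line $\ell(g^{-1}\ga')$. Again by \eqref{eq:mixed}, adjacent labels are at distance $\lessapprox\delta$.

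The \textbf{mass} of a family of vertices, edges or pairs is the integral of its cardinality over $g\in\Ga\backslash G$. By unfolding, the vertices have mass $\lessapprox\delta^{-2}$ and the edges have mass $\sum_w\vol(N_w)\approx\delta^{-2-c}$.

Consider two edges, given by $w$ and $w'$, with a common left vertex. Put $\varrho=\delta+d(p(w),p(w'))$. By \eqref{eq:same}, $\delta$ plus the distance between their right labels is $\approx\varrho$. The lines within $\delta$ of both $p(w)$ and $p(w')$ have measure at most $C\delta^2/\varrho$, so $\vol(N_w\cap N_{w'})\le C/\varrho$. By the Frostman property, the pairs of this kind whose right labels are within $r\ge\delta$ have mass
\[
\lessapprox\sum_{w,w':\ \varrho\lessapprox r}\frac1\varrho\ \lessapprox\ |S|^2r^c\ \approx\ \delta^{-2-c}(r/\delta)^c.
\]
The same bound holds for pairs with a common right vertex. Indeed, by \eqref{eq:mixed} every $h\in w^{-1}N_w$ has type I and satisfies $d(p(h),\ell(w^{-1}))\lessapprox\delta$, so the dual computation applies.

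Fix $\eta=o(1)$ tending to zero slowly. Delete an edge if, for some dyadic $r\in[\delta,1]$, more than $\delta^{-\eta}(r/\delta)^c$ edges share an endpoint with it and have their other label within $r$ of its own. By Markov's inequality this removes at most half of the edge mass. Then repeatedly delete vertices whose degree is less than a quarter of the original ratio of edge mass to vertex mass. This removes at most another quarter.

In what remains, every vertex has degree $\approx\delta^{-c}$, and the label of a random neighbor has a $c$--Frostman law. The remaining left vertices have mass $\gtrapprox\delta^{-2}$.

\medskip\noindent\textbf{Step 4: faster growth.} Fix a remaining left vertex $\ga$, with label $y$. Take two steps of the random walk from $\ga$, reaching a line $m$ and then a point $y'$. Since $c>0$, we have $d(y,y')\gtrapprox1$ with probability at least $1/2$, and we condition on this event. Confining $y'$ to a ball of radius $r$ then confines $m$ to a ball of radius $\lessapprox r$. So the law of $y'$ is $2c$--Frostman. For the same reason, at least half of the lines adjacent to such a $y'$ are at distance $\gtrapprox1$ from $y$.

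By Theorem \ref{thm:OS}, at least $\delta^{-2c-\eps(c)}$ right vertices $\ga'$ have labels at distance $\gtrapprox1$ from $y$. The pairs $(\ga,\ga')$ so obtained have mass $\gtrapprox\delta^{-2-2c-\eps(c)}$. By \eqref{eq:mixed}, each $\ga''=\ga'^{-1}\ga$ satisfies $a(\ga'')=2T+o(T)$ and $b(\ga'')=o(T)$.

The pairs giving one fixed $\ga''$ have mass $\lessapprox1$. Indeed, $h=\ga'^{-1}g$ and $h^{-1}\ga''$ both have type I, so \eqref{eq:p} gives $d(p(h),p(\ga''))\lessapprox\delta$, and this confines $h$ to a set of volume $\lessapprox1$. Hence there are $\gtrapprox\delta^{-2-2c-\eps(c)}$ distinct elements $\ga''$. So $\kappa\ge1+c+\eps(c)/2$, a contradiction. \qed

\section{The singular limit set}\label{sec:limit}

Put $\Ga_R=\{\ga\in\Ga:b(\ga)\le R\}$, and let $\lambda B_\ga\subset\PP$ be the closed ball with center $p(\ga)$ and radius $\lambda e^{-a(\ga)}$. Up to changing constants, the ray from $o$ to $y\in\PP$ passes within bounded distance of $\ga o$ if and only if $\ga\in\Ga_R$ and $y\in\lambda B_\ga$. Theorem \ref{thm:wall} gives
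\begin{equation}\label{eq:length}
\sum_{\ga\in\Ga_R,\ a(\ga)\le T}e^{-a(\ga)}\le e^{o(T)}.
\end{equation}
For disjoint balls we can remove the error term.

\begin{prop}\label{prop:pack}
For every $R$ and all large $\lambda$, the sum $\sum_i e^{-a(\ga_i)}$ is bounded over all families $\ga_i\in\Ga_R$ for which the balls $\lambda B_{\ga_i}$ are disjoint.
\end{prop}

\begin{proof}
Here $C$ depends only on $\Ga$ and $R$. Suppose the sums are unbounded. Apply Lemma \ref{lem:AMS} and keep the elements which use one fixed pair from $F$. We get a finite set $S\subset\Ga\cap\mc S$ such that $b\le C$ on $S$, the sets $sO$ are disjoint, and $L=\sum_Se^{-a(s)}$ is as large as we like. Words $w\in S^n$ have $b(w)\le Cn$. After discarding boundedly many letters, we may assume $\theta(w')\ge b(w)$ for all $w,w'\in S^n$. Let $\pi$ be the product probability measure on $S^n$ with weights $e^{-a(s)}/L$. By (S1) and (S2),
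\begin{equation}\label{eq:weights}
e^{-a(w)}\ge(L/C)^n\pi(w),\qquad\operatorname{area}(wO^*)\ge(L/C)^n\pi(w).
\end{equation}

Call $w\in S^n$ \emph{crowded} if $wO^*$ meets $w'O^*$ for some $w'\in S^n$ with a different first letter. Let $\pi_n$ be the mass of the crowded words, and suppose that $\sum\pi_n<\infty$. Then for some $n_0$, the words in $S^n$ with no crowded suffix of length at least $n_0$ have mass at least $1/2$. Two of these which differ before their last $n_0$ letters have disjoint sets $wO^*$. So the total area of these sets is bounded as $n\to\infty$, contradicting \eqref{eq:weights} when $L>C$. Hence $\pi_n\ge n^{-2}$ for infinitely many $n$.

Let $w$ be crowded, take $\ell\in wO^*\cap w'O^*$, and let $v$ be the shortest nonempty prefix of $w'$ with $\theta(v)\ge b(w)$. Then $\theta(v)=b(w)+O_S(1)$. By (S3), $wo$ and $vo$ lie near the leaf through $o$ with upper endpoint $\ell$. Their horizontal directions from $o$ lie in $wO$ and $vO$, which are separated by a constant depending on $S$. So up to $O_S(1)$, their horizontal distance is $a(w)+a(v)$, and their difference in height is
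\[
a(w)+2b(w)-a(v)-2b(v)=a(w)+a(v)+O_S(1).
\]
Therefore $b(v^{-1}w)=O_S(1)$ and $a(v^{-1}w)\le a(w)+Cn+O_S(1)$. By \eqref{eq:T} there are $O_S(e^{Cn})$ possibilities for $v$. So the sum of $e^{-a}$ over the distinct elements $v^{-1}w$ is at least a constant times $n^{-2}(L/C)^n$. For large $L$ this contradicts \eqref{eq:length}.
\end{proof}

\begin{prop}\label{prop:lines}
Almost every line $\ell\subset\PP$ is a transient subset of $\partial X$. That is, for all $R$ and $\lambda$ it meets only finitely many of the balls $\lambda B_\ga$ with $\ga\in\Ga_R$.
\end{prop}

\begin{proof}
Let $E_R$ be the set of $y\in\PP$ whose ray from $o$ passes within $R$ of infinitely many orbit points. By Vitali's lemma and Proposition \ref{prop:pack}, each ball $\lambda B_\ga$ with $\ga\in\Ga_R$ and $a(\ga)\ge k$ lies in a member of a family $\mc V_k$ of such balls, enlarged five times, whose total radius is bounded independently of $k$. Hence every $E_R$ has finite length, meaning one-dimensional Hausdorff measure.

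Almost every line meets only finitely many members of each $\mc V_k$. If such a line meets infinitely many $\lambda B_\ga$, then an accumulation point of these balls lies in a member of every $\mc V_k$. So if the proposition fails, then some $E_R$ meets a set of lines of positive measure. By Besicovitch's projection theorem \cite[Thm 18.1]{Ma}, $E_R$ meets a $C^1$ curve $\mc C$ in positive length. By the density theorem \cite[Thm 6.2]{Ma}, there is a density point $y\in E_R\cap\mc C$ at which $E_{R'}\setminus\mc C$ has density zero for every integer $R'$.

Choose $\ga_n=g_nh_n\in\Ga$, where $g_n\to\infty$ translates along the ray to $y$ and $h_n\to h$. In the chart $\PP\setminus y^\perp$, the map $g_n$ is a homothety centered at $y$ with ratio $r_n\to0$. Let $m_1$ and $m_2$ be the images under $h^{-1}$ of the tangent line to $\mc C$ at $y$ and of $y^\perp$. By Zariski density there is $\ga\in\Ga$ with $\ga m_1\neq m_1,m_2$. Take a closed disc $D$ centered on $m_1$ such that $D$ misses $m_2$ and $\ga D$ misses $m_1\cup m_2$.

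The set $E_R\cap\ga_nD$ has length at least $r_n/C$. The maps $\ga_n\ga\ga_n^{-1}$ are uniformly bi-Lipschitz on $\ga_nD$, and for large $n$ they send it into $B(y,Cr_n)\setminus\mc C$. They also send $E_R\cap\ga_nD$ into one fixed $E_{R'}$. Indeed, for $g\in G$ the limiting distance between the rays $g[o,y')$ and $[o,gy')$ depends only on the eccentricity of the derivative of $g$ at $y'$. So $E_{R'}\setminus\mc C$ has positive upper density at $y$, a contradiction.
\end{proof}

\section{The linking cocycle}\label{sec:cocycle}

\subsection{Construction}

Fix a countable $\Z\Ga$--module $V$ and a class in $H_3(\Ga;V)=H_3(M;V)$. Represent it by an equivariant cycle $Z$ in $X$ which is finite modulo $\Ga$. We take its simplices to be linear in the projective model of $X$ by positive definite forms, and write $|Z|$ for its support.

The Poincar\'e dual class in $H^2_c(M;V)$ is represented by an equivariant singular cocycle $c_Z$ which vanishes on simplices missing $|Z|$. If $Y$ is a locally finite $2$--cycle with $Y\cap|Z|$ compact, put $Z\cdot Y=c_Z(Y)\in V$. This intersection number is a sum of local contributions from separated pieces of $Y\cap|Z|$, and
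\begin{equation}\label{eq:stokes}
Z\cdot\partial W=0\quad\text{whenever $W\cap|Z|$ is compact.}
\end{equation}
For a transient $1$--cycle $\sigma$ in $\partial X$, let $\lk(\sigma)$ be the intersection number of $Z$ with the cone over $\sigma$. By \eqref{eq:stokes} it does not depend on the apex.

For distinct $x,y\in\PP$, let $[x,y]$ be the path of two chambers from $x$ to the vertex $xy\in\PP^*$ and on to $y$. In analogy with modular symbols \cite{AR}, define
\[
f(x,y,z)=\lk\big([x,y]+[y,z]+[z,x]\big)
\]
whenever the chambers involved are transient. For a generic triple, this is the intersection number of $Z$ with the flat spanned by $x,y,z$. The function $f$ is measurable, alternating and $\Ga$--equivariant. It satisfies the cocycle identity and vanishes on collinear triples.

It follows that for almost every point $p$ and line $m$, there is a function $h_{p,m}\colon m\to V$, unique up to a constant, with $f(p,y,y')=h_{p,m}(y')-h_{p,m}(y)$. The function $\varphi(y)=\varphi_{p,p'}(y)=f(p,p',y)$ satisfies
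\begin{equation}\label{eq:phi}
\varphi(y')-\varphi(y)=f(p,y,y')-f(p',y,y').
\end{equation}
So up to constants, $\varphi$ restricts to $h_{p,m}-h_{p',m}$ on a generic line $m$, to $h_{p,m}$ on a generic line through $p'$, and to $-h_{p',m}$ on a generic line through $p$.

Recall that $\Ga$ is \textbf{neat} if the eigenvalues of each element generate a torsion-free group. We defer the proof of the next proposition to Appendix \ref{app}.

\begin{prop}\label{prop:detect}
If $\Ga$ is neat and $f=0$ almost everywhere, then $[Z]=0$.
\end{prop}

\subsection{The cocycle is carried by the wall}

\begin{prop}\label{prop:flux}
For almost every triangle $\Delta\subset\PP$ with vertices $x,y,z$, we have $f(x,y,z)=\lk(\partial\Delta)$.
\end{prop}

\begin{proof}
For an interval $I$ from $y$ to $y'$ in a line $\ell$, put $u(I)=\lk([y,y']-I)$. By Proposition \ref{prop:lines} this is defined for almost every $I$, and it suffices to show that it vanishes. In any suitably oriented leaf with upper endpoint $\ell$ we have $u(I)=Z\cdot\partial U_x(I)$. Put $u(\ell)=Z\cdot\partial U_x$. Let $\mc B\subset\PP^*$ be the set of lines in which $u(I)\ne0$ for a set of intervals of positive measure, and let $\mc B^*\subset\PP$ be the dual set. Suppose that $\mc B$ has positive measure.

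Fix an interval $I_0\subset[e_1,e_2]$. Let $\mc A_R$ be the set of frames $g$ for which $x=go$ is within $R$ of $\Ga o$, $u(gI_0)\neq0$, and
\[
|Z|\cap\big(\partial U_x\cup\partial U_x(gI_0)\big)\subset B(x,R).
\]
Their leaves are not transient, by \eqref{eq:stokes}. Consider the leaf of a generic pair $(p,\ell)\in\PP\times\mc B$. Its vertical lines and the boundaries of its upper and lower cones are transient. In particular, $U_x\setminus U_{x'}$ always meets $|Z|$ in a bounded set, since it lies within bounded distance of $\partial U_x$. By Lemma \ref{lem:rec}, for some $R$ the base points of the frames of $\mc A_R$ in this leaf include a point $x$ and divergent sequences $x_k^+$ and $x_k^-$, lying no lower and no higher than $x$ respectively.

We claim that for any two such base points $x,x'$, either $B(x',R)$ meets $U_x$ or $B(x,R)$ meets $U_{x'}$. Otherwise let $g$ be the frame at $x$, and let $W$ be the closure of $U_x(gI_0)\setminus U_{x'}$. Near $|Z|$ its boundary agrees with $\partial U_x(gI_0)$. Then \eqref{eq:stokes} gives $u(gI_0)=0$, which is false.

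By the claim, $x_k^+$ stays within bounded distance of $U_x$, and $x_k^-$ within bounded distance of $D_x$. These points are close to the orbit, so by transience they lie deeper and deeper inside these cones. Hence the cones $U_{x_k^-}$ exhaust the leaf, while the cones $U_{x_k^+}$ leave every compact set. After passing to subsequences, the horizontal projections of $x_k^+$ and $x_k^-$ converge to points $\xi,\zeta\in\ell$.

Let $I\subset\ell$ be a generic interval. Let $Y$ be $U_x(I)$, $D_x(I)$, or the vertical half-space over $I$. Apply \eqref{eq:stokes} to the closure of $Y\cap U_{x_k^-}\setminus U_{x_k^+}$. For large $k$, its boundary meets $|Z|$ in all of $|Z|\cap\partial Y$, and otherwise only in those balls $B(x_k^\pm,R)$ which lie in $Y$. Thus $Z\cdot\partial Y=\big(1_Y(x_k^+)-1_Y(x_k^-)\big)u(\ell)$. The three choices of $Y$ give
\[
u(I)=1_I(\xi)\,u(\ell),\qquad Z\cdot\partial D_x(I)=-1_I(\zeta)\,u(\ell),\qquad f(p,y,y')=\big(1_I(\xi)-1_I(\zeta)\big)u(\ell).
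\]
By the first identity, $u(\ell)\ne0$ and $\xi=\xi(\ell)$ depends only on $\ell$. By the second, $p\in\mc B^*$ and the line $m_p=p\zeta$ depends only on $p$. As $p$ was generic, $\mc B^*$ has full measure. By duality so does $\mc B$.

The third identity now says that $f(p,y,y')=u(I)$ for almost every $p$ and almost every $I$ missing $m_p$. By \eqref{eq:phi}, $\varphi_{p,p'}$ is almost everywhere constant on each component of $\PP\setminus(m_p\cup m_{p'})$.

On the other hand, let $m$ be a generic line through $p$. Since $\xi(m)\in m$, the law of $\xi$ has no atoms, so it charges only countably many lines. For generic $p'$ the line $m_{p'}$ is not one of them. So $\xi(m)\notin m_{p'}$, and also $\xi(m)\ne p$. But $\varphi_{p,p'}$ restricts to $-h_{p',m}$ on $m$, and this function jumps at $\xi(m)$. This is a contradiction.
\end{proof}

\subsection{The shadow of the cycle}

Choose a generic point $o'\notin|Z|$. By transversality, the three-dimensional cone from $o'$ over $\PP$ meets each simplex of $Z$ in a set of dimension at most $1$. Let $\Sigma$ be the set of $y\in\PP$ whose ray from $o'$ meets $|Z|$. Let $\Sigma_t$ and $\Sigma_{\ge t}$ be the subsets for which this happens at distance exactly $t$, and at least $t$, from $o'$.

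For suitable $R$ and $\lambda$, which we now fix, $\Sigma$ is a union over $\ga\in\Ga_R$ of semialgebraic subsets of $\lambda B_\ga$ with dimension at most $1$ and bounded complexity. Capping the cone over $\partial\Delta$ at distance $t$ and using Proposition \ref{prop:flux}, we find for almost every solid triangle $\Delta$ that
\begin{equation}\label{eq:cap}
\partial\Delta\cap\Sigma_{\ge t}=\emptyset\ \text{ and }\ \Delta\cap\Sigma_t=\emptyset\quad\Longrightarrow\quad f(\Delta)=0.
\end{equation}
For $t=0$ the second condition is automatic.

\section{Proof of Theorem \ref{thm:main}: Slow growth}\label{sec:slow}

In this section we assume
\begin{equation}\label{eq:slow}
\#\{\ga\in\Ga:\theta(\ga)\le T\}\le e^{(1+o(1))T}
\end{equation}
and prove that $f=0$ almost everywhere. A function on a line has \textbf{at most $k$ jumps} if it agrees almost everywhere with a function that is locally constant off $k$ points.

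\begin{lemma}\label{lem:two}
Almost every $h_{p,m}$ has at most two jumps.
\end{lemma}

\begin{proof}
Consider the invariant set of leaves for which $h_{p,m}$ is not constant. Arbitrarily short intervals in $m$ then span flats which meet $|Z|$. So for a fixed large $R_0$, the set $\Pi$ of orbit points within $R_0$ of the leaf is infinite. Its projection to the hyperbolic plane is almost surely proper, because vertical lines are transient.

We first find an equivariant boundary point, by Patterson's averaging. The elements of $H$ with Cartan projection near that of $\ga$ have measure at most $Ce^{\theta(\ga)}$. By \eqref{eq:hit}, the leaves which meet a given compact set and have $\ga o\in\Pi$ therefore have measure at most $Ce^{-\theta(\ga)}$. So \eqref{eq:slow} implies that, almost surely, $\sum_{\ga o\in\Pi}e^{-s\theta(\ga)}<\infty$ for all $s>0$.

Normalize these weights and project them to the closed hyperbolic disc. Let $\mu$ be a weak-$*$ limit as $s\to0$, taken in the space of measurable fields of probability measures over the leaves. Translation by an element of $\Ga$ changes the weights by a factor tending uniformly to $1$, so $\mu$ is equivariant. The sums tend to infinity, so $\mu$ is carried by the circle $m$.

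If $\mu$ had no atom of mass at least $1/2$, it would have a barycenter \cite{DE}. The points of $\Pi$ projecting closest to the barycenter would form an equivariant nonempty finite set. The frames of the leaf within $R_0+1$ of this set would then violate Lemma \ref{lem:rec}. So almost surely $\mu$ has one or two such atoms.

Let $\mc E$ be the set of $(p,y,y',\xi)$ with $f(p,y,y')\neq0$ and $\xi$ one of these atoms for the leaf of $(p,yy')$. Give it the $G$--invariant measure on triples, which on each leaf is $dy\,dy'/(y-y')^2$. Almost every flat is transient, and those in $\mc E$ meet $|Z|$. Choosing a nearest orbit point thus gives a fundamental domain for $\Ga$ in $\mc E$ of finite measure $v$.

Take an affine coordinate on $m\setminus\{\xi\}$. Replacing $y$, or replacing $y'$, by the midpoint $(y+y')/2$ is an equivariant bijection which doubles the measure. The two preimages of $\mc E$ each have covolume $v/2$, and they cover $\mc E$ by additivity. So they are essentially disjoint. That is, for almost all $y,y'$, the value of $h_{p,m}$ at the midpoint equals its value at $y$ or at $y'$. Each level set and its complement are then midpoint convex almost everywhere. The midpoint of two density points of such a set has a neighborhood essentially contained in it, so both are intervals up to null sets. Hence $h_{p,m}$ has at most one jump other than $\xi$.
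\end{proof}

Fix a generic pair $(p,p')$, and choose affine coordinates on $\PP\setminus pp'$ in which the lines through $p$ are vertical and those through $p'$ are horizontal. Then $\varphi=\varphi_{p,p'}$ has at most two jumps on almost every vertical or horizontal line, and at most four on almost every line. So its level sets form a partition of locally finite perimeter.

We use the structure theory of such partitions \cite[Thms 3.103, 3.108, 4.17]{AFP}. There is a rectifiable jump set $J$. At each of its points, $\varphi$ blows up to two different constants on the two sides of a tangent line. Outside $J$ and a set of length zero, every point is a density point of a level set. Almost every line in a given direction avoids the exceptional set and crosses $J$ transversally, and the one-sided limits of $\varphi$ along it are these blow-up values.

\begin{lemma}\label{lem:axis}
The tangent to $J$ is almost everywhere vertical or horizontal. For almost every $m$, the functions $h_{p,m}$ and $h_{p',m}$ have no common jump.
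\end{lemma}

\begin{proof}
Work in a bounded part of the plane. Let $m$ be a random line with bounded density and with slope in a compact subset of $\R\setminus\{0\}$. Subdivide it into equal cells, with length uniform in $[r,2r]$ and with uniform offset. A cell with endpoints $y,y'$ is the diagonal of an axis-parallel rectangle. Call its other corners $z$ and $z'$, with $z$ at the same height as $y$.

We claim that with probability tending to $1$ as $r\to0$, all cells satisfy $f(y,z,y')=f(y,z',y')=0$. Fix $\eta>0$. By Proposition \ref{prop:lines} there is $t$ with the following property: $\Sigma_{\ge t}$ is covered by a family $\mc F$ of balls $\lambda B_\ga$, and with probability at least $1-\eta$ the line $m$ misses all the tripled balls $3\lambda B_\ga$ of this family.

By Proposition \ref{prop:pack}, there is a finite disjoint subfamily of $\mc F$ whose total radius is within $\eta$ of the supremum over all disjoint subfamilies. The balls of $\mc F$ which meet it are covered by finitely many tripled balls. By Vitali's lemma, the others are covered by balls of total radius at most $5\eta$. When $m$ misses the tripled balls and $r$ is small, our triangles miss the first set and also miss the compact set $\Sigma_t$. The union of their boundaries meets a given ball of radius $r'$ with probability at most $Cr'$, whatever the ratio $r'/r$. The claim follows from \eqref{eq:cap}.

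Along a subsequence, the claim holds for almost every fixed $m$. When it holds, the cocycle identity and \eqref{eq:phi} give
\begin{equation}\label{eq:rect}
f(p,y,y')=\varphi(z)-\varphi(y)=\varphi(y')-\varphi(z').
\end{equation}
Apply this to the cell containing a given point $x\in m$. After rescaling by $1/r$ about $x$, the corners $z$ and $z'$ have fixed absolutely continuous laws. So with probability tending to $1$, the values of $\varphi$ at the four corners are those of the blow-up at $x$.

Suppose that $x\in J$, and that the slopes of the tangent line and of $m$ have opposite signs. With probability bounded below, the tangent line separates $y$ from the other three corners, contradicting \eqref{eq:rect}. Since $m$ may have a slope of either sign, this proves the first assertion.

If $x\notin J$, or if the tangent at $x$ is horizontal, then \eqref{eq:rect} shows that $x$ is not a jump of $h_{p,m}$. So the jumps of $h_{p,m}$ have vertical tangents. Symmetrically, those of $h_{p',m}$ have horizontal tangents.
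\end{proof}

\begin{prop}\label{prop:slow}
If \eqref{eq:slow} holds, then $f=0$ almost everywhere.
\end{prop}

\begin{proof}
Otherwise $\varphi$ is nonconstant for a set of pairs $(p,p')$ of positive measure. Up to length zero, the essential boundary of a bounded planar set of finite perimeter is a union of rectifiable Jordan curves \cite{ACMM}. So $J$ contains almost all of a rectifiable arc.

Choose two generic linear functionals whose level lines have slopes of opposite signs. On the arc, each takes almost every value at most four times. A continuous function with this property is monotone on some subinterval. Indeed, otherwise we could repeatedly pass to a strict peak or valley, producing open sets of values taken arbitrarily often. So both functionals are monotone on a subarc. By Lemma \ref{lem:axis}, the unit tangent is almost everywhere one of the four axis vectors, and the signs of the two functionals distinguish these. The subarc is therefore an axis-parallel segment, which by symmetry we may take to be vertical.

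For almost all horizontal lines $m,m'$ crossing this segment, $h_{p,m}$ and $h_{p,m'}$ jump on the same line through $p$. Since $p'=m\cap m'$, the triple $(p,m,m')$ is generic. This contradicts the dual of the second assertion of Lemma \ref{lem:axis}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}: Fast growth}\label{sec:fast}

Now suppose that \eqref{eq:slow} fails. We will show that if $f\neq0$, then $\Sigma$ is too long.

\subsection{A semigroup with few overlaps}

For some $0<c<1/2$ there are arbitrarily large pairs $(a_0,b_0)$ such that at least $e^{(1+2c)(a_0+b_0)}$ elements of $\Ga$ have $(a,b)$ within $C$ of $(a_0,b_0)$. Taking inverses if needed, we may assume $a_0\ge b_0$. By Lemma \ref{lem:AMS} we may take these elements in $\mc S$. By (S3) and discreteness, each set $s\mc O$ meets boundedly many of the others. So we may select a set $S_0$ of $\asymp e^{(1+c)(a_0+b_0)}$ of them with the sets $s\mc O$ disjoint.

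To ensure Zariski density, fix generic $\ga_1,\dots,\ga_k\in\Ga$ such that the elements $\ga_i^{-1}\ga_j$ generate a Zariski-dense group. For $1\ll N\ll N'$, the set $S_1=\{\ga_0^N\ga_i\ga_0^{N'}\}$ lies in $\mc S$, and its sets $s\mc O$ are disjoint. Put $S=S_0S_1$. Then $S$ generates a Zariski-dense group, and the sets $s\mc O$ with $s\in S$ are disjoint.

Let $\alpha,\beta>0$ be the almost sure limits of $a(w)/n$ and $b(w)/n$ for uniform $w\in S^n$. By (S1) they are within $C$ of $a_0$ and $b_0$. So for large $a_0$,
\begin{equation}\label{eq:entropy}
\alpha+\beta<\log|S|<2\alpha+\beta.
\end{equation}
A sequence $\omega\in S^{\mathbf N}$ determines the flag $(p_\omega,\ell_\omega)=\bigcap_n\omega_1\cdots\omega_n\mc O$, and this flag determines $\omega$. Let $\nu$ be the law of $p_\omega$. It is the stationary measure on $\PP$ for the uniform measure on $S$. Let $\nu^-$ be the stationary measure for $S^{-1}$.

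We quote two results. By Rapaport \cite{Ra} and Ledrappier--Lessa \cite{LL}, $\nu$ is exact dimensional, and so is its radial projection from $\nu^-$--almost every point; see \cite[Prop 7.7]{LPX}. By Li--Pan--Xu \cite[Thm 1.8]{LPX}, for a finitely supported measure generating a discrete Zariski-dense subgroup of $G$, these projections have dimension $\min\{1,h_{\mathrm{RW}}/\alpha\}$, where $h_{\mathrm{RW}}$ is the random walk entropy. Here $h_{\mathrm{RW}}=\log|S|$, so the projections have dimension $1$.

The next lemma is a relative of results of Hochman--Rapaport \cite{HR} on self-affine measures. Its proof uses C\'ordoba's $L^2$ argument \cite{Co}.

\begin{lemma}\label{lem:inj}
The point $p_\omega$ almost surely determines $\omega$.
\end{lemma}

\begin{proof}
Put $r=e^{-\alpha n}$, $\delta=e^{-(\alpha+\beta)n}$ and $N=r/\delta$. We use the notation $\lessapprox$ as $n\to\infty$. A typical $wO$ is covered by $\lessapprox N$ balls of radius $\delta$. So by \eqref{eq:entropy}, $d=\dim\nu$ is at most $(\log|S|+\beta)/(\alpha+\beta)<2$.

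Suppose the lemma fails, and let $\omega,\omega'$ be conditionally independent given $p_\omega=p_{\omega'}$. For some $0<\tau<1$, the lines $\ell_\omega$ and $\ell_{\omega'}$ make an angle at least $\tau$ with probability at least $\tau$. Call $w\in S^n$ \emph{good} if the following hold.
\begin{enumerate}
\item $wO$ has length $\approx r$ and width $\approx\delta$, and any ball of radius $\approx r$ meeting it has $\nu$--measure $\lessapprox r^d$.
\item At least half of the measure $w\nu$ lies on points $y$ with $\nu(B(y,\delta))\gtrapprox\delta^d$.
\item Any set of $w\nu$--measure at least $\tau/2$ needs $\gtrapprox N$ balls of radius $\delta$ to cover it.
\end{enumerate}
Words are good with probability tending to $1$. For (1) and (2) this follows from exact dimensionality. For (3), take $q'$ with law $\nu^-$, independent of $w$. Then $q=w^{-1}q'$ also has law $\nu^-$. Both points are close to $[e_3]$, and $w$ contracts the pencil of lines joining $q$ to $O$ by a factor $\asymp e^{-a(w)}$. So the preimage in $O$ of a $\delta$--ball subtends an angle $\lessapprox1/N$ at $q$. Now (3) follows because the projection of $\nu$ from $q$ has exact dimension $1$.

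Hence there is a good $w$ such that, conditionally on $\omega$ beginning with $w$, with probability at least $\tau/2$ the angle is at least $\tau$ and $\omega'$ begins with a good word $w'$. By (3), we obtain $\approx N$ good rectangles $w'O$ which cross $wO$ at $\delta$--separated points and at angles at least $\tau/2$.

Suppose two of them cross $wO$ at distance $j\delta$ from each other. If they meet, then their angle is $\gtrapprox j/N$ unless $j\lessapprox1$. In either case they share $\lessapprox N/j$ squares of the $\delta$--grid. The sum of the overlaps over all pairs is thus $\lessapprox N^2$. By (2) and (3), each rectangle contains $\gtrapprox N$ squares holding a point as in (2). By Cauchy--Schwarz, their union contains $\gtrapprox N^2$ such squares. Then (1) gives $N^2\delta^d\lessapprox r^d$. So $d\ge2$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:mult}
For every $\eta>0$ and all large $n$, there is $S_n\subset S^n$ with $|S_n|\ge|S|^n/2$ such that $\theta\le(\alpha+\beta+\eta)n$ on $S_n$, and each point lies in at most $e^{\eta n}$ of the sets $wO$ with $w\in S_n$.
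\end{lemma}

\begin{proof}
Fix a small $\eta'>0$. By Lemma \ref{lem:inj} there are disjoint compact sets $Q_s\subset\PP$, indexed by $s\in S$, such that $p_\omega\in Q_{\omega_1}$ with probability greater than $1-\eta'$. Let $S_n$ consist of the words which satisfy the bound on $\theta$ and extend to a sequence for which this inclusion fails at no more than $2\eta'n$ of the first $n$ shifts. The ergodic theorem gives $|S_n|\ge|S|^n/2$.

Suppose $y\in s_1\cdots s_nO$. The point $(s_1\cdots s_k)^{-1}y$ lies in $s_{k+1}\cdots s_nO$, which has tiny diameter unless $n-k$ is bounded. At a non-exceptional position, $s_{k+1}$ is therefore the index of the set $Q_s$ nearest to this point. So $w$ is determined by $y$, the exceptional positions, the letters at those positions, and boundedly many final letters. For small $\eta'$ this leaves at most $e^{\eta n}$ possibilities.
\end{proof}

\subsection{The length of the shadow}

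\begin{prop}\label{prop:fast}
If \eqref{eq:slow} fails, then $f=0$ almost everywhere.
\end{prop}

\begin{proof}
Suppose not. Applying a power of $\ga_0$, we find a positive measure set of triangles with $f\ne0$ inside a closed disc $O_0$ in the interior of $O$. Let $w\in S^n$. By equivariance and \eqref{eq:cap}, the boundary of almost every one of these triangles meets $w^{-1}\Sigma$. So the set of lines meeting $O_0\cap w^{-1}\Sigma$ has measure bounded below, independently of $w$. Hence any cover of this set by balls has total radius bounded below. By (S2), any cover of $\Sigma\cap wO_0$ by balls has total radius at least $e^{-\theta(w)}/C$.

Choose $r_n=e^{-Cn}$ so small that, for every $w\in S^n$, a ball of radius $r_n$ which meets $wO_0$ lies in $wO$. We claim that $\Sigma$ has a cover by balls of radius at most $r_n$ and total radius $e^{o(n)}$. The pieces of $\Sigma$ with $5\lambda e^{-a(\ga)}\le r_n$ have such a cover of bounded total radius, by Vitali's lemma and Proposition \ref{prop:pack}. Each remaining piece is semialgebraic, of dimension at most $1$ and bounded complexity. So it is covered by $Ce^{-a(\ga)}/r_n$ balls of radius $r_n$ \cite[Ch.\ 5]{YC}. The claim now follows from \eqref{eq:length}.

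By Lemma \ref{lem:mult}, each ball of this cover meets at most $e^{\eta n}$ of the sets $wO_0$ with $w\in S_n$. Summing over $S_n$ gives
\[
|S|^n\,e^{-(\alpha+\beta+\eta)n}\le e^{\eta n+o(n)}.
\]
For small $\eta$ this contradicts \eqref{eq:entropy}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\Ga$ is neat, then Propositions \ref{prop:slow}, \ref{prop:fast} and \ref{prop:detect} give $H_3(\Ga;V)=0$ for all countable $V$. Taking direct limits gives the same for all $V$, so $\hd(\Ga)\le2$ by dimension shifting. A finitely generated $\Ga$ has a neat subgroup of finite index, and the two have the same homological dimension because $\hd(\Ga)$ is finite \cite{Bi}. In general, $\Ga$ is a directed union of finitely generated Zariski-dense subgroups, none of which is a lattice, and homology commutes with directed unions. The last assertion of the theorem follows from \cite{BS}.
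\end{proof}

\appendix

\section{Proof of Proposition \ref{prop:detect}}\label{app}

Assume that $\Ga$ is neat and that $f=0$ almost everywhere. Let $M_\eps\subset M$ be the image of the set of points moved less than $\eps$ by some nontrivial element of $\Ga$.

\subsection{Pushing the cycle into the thin part}

We cone off to generic points at infinity, in the spirit of Gromov's random fillings \cite{Gr}.

\begin{lemma}\label{lem:push}
For every $\eps>0$, the class $[Z]$ is the image of a class in $H_3(M_\eps;V)$ which itself comes from $H_3(M_{\eps'};V)$ for every $\eps'<\eps$.
\end{lemma}

\begin{proof}
Let $\Phi(x)$ be the visual measure at $x$ of the flags whose sector from $x$ passes within distance $2$ of $|Z|$. Let $\mc N$ be the $20$--neighborhood of $|Z|$, and let $A^+$ be the positive diagonal chamber. Sectors over one flag from nearby points stay close, so
\[
\sup_{B(go,10)}\Phi\le C\int_{A^+}\int_K1_{\mc N}(gka\,o)\,dk\,da.
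\]
The right side lies in $L^2(M)$, by the operator bound preceding \eqref{eq:T}. Fix a small $\eta>0$. The $10$--neighborhood of $\{\Phi\ge\eta\}$ then has finite volume in $M$. So its $5$--neighborhood meets each $M\setminus M_{\eps'}$ in a bounded set.

Take the barycentric subdivision of a triangulation of $M$ by simplices of diameter less than $1$, and lift it to $X$. We choose equivariantly a point $p_x\in\PP$ for each vertex $x$, in order of the dimension of the simplex with barycenter $x$. Each vertex has boundedly many earlier neighbors. Call $(p,p')$ \emph{bad at $x$} if the cone from $x$ over $[p,p']$ passes within distance $2$ of $|Z|$. Such pairs have visual measure at most $2\Phi(x)$. We impose three conditions on $p_x$.
\begin{enumerate}
\item If $\Phi(x)<\eta$, then the $p'$ with $(p_x,p')$ bad at $x$ have visual measure at most $\sqrt\eta$.
\item If $x'$ is an earlier neighbor with $\Phi(x')<\eta$, then $(p_{x'},p_x)$ is not bad at $x'$.
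\item The point $p_x$ avoids a null set, supplied by Fubini's theorem, so that in the end all edges give transient paths and all triangles give $f=0$.
\end{enumerate}
These exclude visual measure at most $C\sqrt\eta<1$, so the choice is possible.

For an edge $e$ from $x'$ to a later vertex $x$, let $Y_e$ be the cone from $x'$ over $[p_{x'},p_x]$, together with the strip swept out by the rays from $e$ to $p_x$. Its boundary consists of $e$ and the rays $[x,p_x)$ and $[x',p_{x'})$. Put $\chi(e)=c_Z(Y_e)$. A triangle minus the chains $Y_e$ of its sides is a cycle, and it is boundedly homotopic to the cone which defines $f$ on the three chosen points. So $c_Z=d\chi$ as simplicial cochains.

If $\Phi(x')<\eta$, then $Y_e$ misses $|Z|$ and $\chi(e)=0$. So modulo $\Ga$, only finitely many edges in the support of $\chi$ have a closed star which leaves $M_{\eps'}$. Setting $\chi$ to zero on those edges gives a cochain $\chi_{\eps'}$. The cocycle $d\chi_{\eps'}$ has compact support in $M_{\eps'}$ and represents $[c_Z]\in H^2_c(M;V)$. For $\eps'<\eps$, the cochain $\chi_\eps-\chi_{\eps'}$ has compact support in $M_\eps$. The lemma follows by Poincar\'e duality.
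\end{proof}

\subsection{The homology of the thin part}

A discrete Zariski-dense subgroup of $G$ which contains a lattice in the unipotent radical of a proper parabolic subgroup is a lattice. This is due to Oh and Benoist--Oh; see \cite{BM} for the general theorem. So $\Ga$ contains no such \textbf{horospherical lattice}.

Fix $\eps$ with $2\eps$ less than the Margulis constant. Since $\Ga$ is neat, two elements which move a common point less than $2\eps$ generate a group with connected nilpotent Zariski closure. In particular, the semisimple part of each commutes with both. Call a nontrivial element \textbf{singular} if it is conjugate to some $\diag(t,t,t^{-2})$. Let $Y\subset X$ be the set of points moved less than $2\eps$ by a nontrivial element which is not singular.

\begin{lemma}\label{lem:Y}
The stabilizer of each component of $Y$ has homological dimension at most $2$.
\end{lemma}

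\begin{proof}
Consider two non-singular elements which move a common point less than $2\eps$. If one has three distinct eigenvalues, then so does the other, and they lie in the same maximal torus. The stabilizer of a component containing such a point normalizes this two-dimensional torus, which proves the lemma for that component.

Otherwise both elements have nontrivial unipotent parts. A unipotent $u\ne1$ determines a flag, namely the image and kernel of the last nonzero power of $u-1$. We claim that the two flags agree. If either element has a nontrivial semisimple part, then both unipotent parts lie in one one-parameter subgroup of its centralizer. If both elements are unipotent, then they commute, for otherwise they generate a lattice in a maximal unipotent subgroup. Commuting unipotents with different flags are transvections which generate a horospherical lattice of rank two. This proves the claim. So the stabilizer fixes a flag, and a finite index subgroup $D$ of it is upper triangular with positive diagonal entries.

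The group $D_0$ of unipotent elements of $D$ contains $[D,D]$, and it is abelian of rank at most $2$. Suppose its rank is $2$. Then $\log D_0$ spans a plane $\langle xE_{12}+yE_{23},E_{13}\rangle$ with $xy\ne0$. Elements of $D$ preserve this plane and its area, which forces $D=D_0$. If the rank is at most $1$, then $D_0$ is central and $D$ is nilpotent. Either $D=D_0$, or $D$ centralizes a nontrivial semisimple element. In the latter case its Zariski closure is a nilpotent subgroup of $\GL(2,\R)$, which has dimension at most $2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:detect}]
A singular element translates a unique leaf $P$ vertically. Those belonging to one leaf form, with the identity, a cyclic group. Let $X_P$ be the set of points moved less than $\eps$ by a nontrivial element of this group. If $x\in X_P\cap X_{P'}$ with $P\ne P'$, then the corresponding elements $\ga,\ga'$ commute, and one of $\ga\ga'^{\pm1}$ has three distinct eigenvalues. So $x\in Y$. The set $Y'=Y\cup\bigcup_PX_P$ contains the preimage of $M_\eps$, and by excision
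\[
H_3(\Ga\backslash Y',\Ga\backslash Y;V)=\bigoplus_{P\bmod\Ga}H_3\big(\Ga_P\backslash X_P,\ \Ga_P\backslash(X_P\cap Y);V\big),
\]
where $\Ga_P$ is the stabilizer of $P$.

Consider the image in this group of the class from Lemma \ref{lem:push}. Fix $P$, and let $\eps'<\eps$ be less than the translation length of its cyclic group. The preimage of $M_{\eps'}$ misses $X_P\setminus Y$, so the component at $P$ vanishes. Hence $[Z]$ comes from $H_3(\Ga\backslash Y;V)$. On each component of $\Ga\backslash Y$, the map to $H_3(\Ga;V)$ factors through the third homology of the stabilizer, which is zero by Lemma \ref{lem:Y}. So $[Z]=0$.
\end{proof}

\end{document}
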